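\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{Id}
\numberwithin{equation}{section}

\begin{document}

\title{Polynomial decay for every damping is a rigid property of flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a flat torus, a damping that is positive on an arbitrarily small open set makes the energy of waves decay polynomially. We prove a converse, in every dimension. First, a smooth metric close to a flat one has this property \emph{only if it is flat}. Every other metric in a neighbourhood has an open set on which no damping gives any polynomial rate, and from which the Schr\"odinger group is not observable. No genericity or analyticity is assumed.

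Second, for an arbitrary metric on the torus, the same property forces the geodesic flow to be completely integrable near each of its Diophantine invariant graphs.

Both results follow from an alternative in Hamiltonian dynamics: every small smooth perturbation of a convex integrable system either is smoothly integrable, or has a Diophantine invariant torus that does not project onto the configuration space.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\part{Damped waves on curved tori}

\section{Decay with an arbitrary damping: known results}

Let $(X,g)$ be a smooth closed connected Riemannian manifold, with Laplace--Beltrami operator $\Delta\le 0$, and let $0\le b\in L^\infty(X)$. We consider
\begin{equation}\label{eq:wave}
\d_t^2u-\Delta u+b(x)\d_tu=0,\qquad (u,\d_tu)|_{t=0}=(u_0,u_1).
\end{equation}
The energy $E(u,t)=\frac12(\|\nabla u(t)\|_{L^2}^2+\|\d_tu(t)\|_{L^2}^2)$ is nonincreasing. The equation is \emph{stable at rate $t^{-\alpha}$} if all solutions satisfy
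$$E(u,t)^{1/2}\le Ct^{-\alpha}(\|u_0\|_{H^2}+\|u_1\|_{H^1}),\qquad t>0.$$
The Schr\"odinger group is \emph{observable} from an open set $U$ if, for some $T,C>0$,
$$\|v\|_{L^2}^2\le C\int_0^T\|e^{it\Delta}v\|^2_{L^2(U)}\,dt,\qquad v\in L^2(X).$$

For continuous $b$, the decay is exponential when every geodesic meets $\{b>0\}$ \cite{RT,BLR}. Without this condition the only general rate is logarithmic \cite{Leb}. Anantharaman and L\'eautaud \cite[Theorem~2.3]{AL} proved that Schr\"odinger observability implies stability at rate $t^{-1/2}$. On a flat torus, observability holds from every nonempty open set (see \cite{Jaf,Kom,AM}, and \cite{AFM} for arbitrary lattices), so \emph{every} nonzero continuous damping gives polynomial decay. The dependence of the exponent on $b$ is studied in \cite{AL} and in many later works, such as \cite{Sta,DK,Sun,DKP}. All of these keep the metric flat.

\bigskip
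The principle guiding \cite{AL} is that the decay is governed by the stability of the undamped geodesics. It leads to a geometric question: on which manifolds does every damping give polynomial decay? Negatively curved surfaces are examples \cite{DJN}, and they form an open set of metrics. Our purpose is to find all the examples near a flat torus.

Perturbations of lower order have been studied. A smooth potential does not destroy observability on a flat torus \cite{AM,BZ}. Stronger perturbations can produce concentration, as in Wunsch's example in \cite{AFM} and in \cite{MR}. For magnetic potentials on $\T^2$, Le Balc'h, Niu and Sun \cite{LNS} give a condition on the observation set, involving the critical points of the averaged potential.

\bigskip
For perturbations of the metric, one obstruction is classical. Nonresonant elliptic closed geodesics and Diophantine invariant tori carry quasimodes of infinite order \cite{Ral,CdV,Laz}. However, the tori given by the usual KAM theorem are graphs over $\T^d$, so they meet every damping. One needs the \emph{secondary} tori that appear inside resonances. These have been constructed under nondegeneracy or genericity assumptions on the perturbation \cite{MNT,BC,BBCZ}.

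Such results do not describe a whole neighbourhood of a flat metric. In a neighbourhood, the first active resonance may have arbitrarily high order, it may be invisible to first order perturbation theory, and its effective potential may be arbitrarily degenerate. We treat all these cases, and find that the only examples near a flat metric are the flat ones.

\section{Main results}

Throughout, $d\ge2$, $\T^d=(\R/2\pi\Z)^d$, and all metrics and Hamiltonians are $C^\infty$. We write $(x,\xi)\in T^*\T^d=\T^d\times\R^d$ and $\pi(x,\xi)=x$. The $C^s$ norm is denoted by $\|\cdot\|_s$, and $B_\rho\subset\R^d$ is the closed ball of radius $\rho$ centred at $0$.

\subsection{Rigidity of flat tori}

\begin{definition}
A nonempty open set $U\subset\T^d$ is \emph{invisible} for $g$ if there are $s_j\to+\infty$ and smooth functions $u_j$ with $\|u_j\|_{L^2}=1$ and
$$\|(\Delta+s_j^2)u_j\|_{L^2}+\|u_j\|_{L^2(U)}=O(s_j^{-\infty}).$$
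\end{definition}

If $U$ is invisible, no damping vanishing outside $U$ gives a polynomial rate (Lemma~\ref{l:slow}).

\begin{theorem}\label{t:rigid}
There is an integer $r=r(d)$ such that every flat metric on $\T^d$ has a $C^r$ neighbourhood $\mathcal U$ with the following property. For smooth $g\in\mathcal U$, the five assertions below are equivalent.
\begin{enumerate}
\item[(i)] The metric $g$ is flat.
\item[(ii)] The Schr\"odinger group is observable from every nonempty open set.
\item[(iii)] For every smooth $b\ge0$, $b\not\equiv0$, Equation~\eqref{eq:wave} is stable at rate $t^{-1/2}$.
\item[(iv)] For every smooth $b\ge0$, $b\not\equiv0$, there is $\alpha>0$ such that \eqref{eq:wave} is stable at rate $t^{-\alpha}$.
\item[(v)] No open set is invisible.
\end{enumerate}
\end{theorem}

The new implication is (v)$\Rightarrow$(i). It leaves no intermediate regime: near a flat metric, either every smooth nonzero damping gives the rate $t^{-1/2}$, or one of them gives no polynomial rate at all. For example, the second case occurs for $g=c(x)^{-2}dx^2$ whenever the wave speed $c$ is nonconstant and $C^r$-close to $1$.

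Our second result allows metrics far from flat. The geodesic flow is generated by $H_g(x,\xi)=|\xi|_g^2$.

\begin{definition}
A vector $\omega\in\R^d$ is \emph{Diophantine} if $|m\cdot\omega|\ge\gamma|m|^{-\tau}$ for some $\gamma,\tau>0$ and all $m\in\Z^d\setminus\{0\}$. A \emph{Kronecker torus} of a Hamiltonian is a smooth embedded invariant Lagrangian torus on which the flow is smoothly conjugate to $\theta\mapsto\theta+t\omega$, with $\omega$ Diophantine.
\end{definition}

\begin{theorem}\label{t:graph}
Let $g$ be any smooth metric on $\T^d$, and let $\K$ be a Kronecker torus of $H_g$ which is a smooth graph over $\T^d$. If $g$ satisfies one of (ii)--(v), then $H_g$ has $C^\infty$ action--angle coordinates in a full neighbourhood of $\K$.
\end{theorem}

Thus the usual KAM picture, in which invariant graphs are accumulated by broken resonances, always comes with a damping that has no polynomial rate.

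\subsection{An alternative for nearly integrable Hamiltonians}

Both theorems rest on the next statement. We call a map $\Phi$ from $\T^d\times B_\rho$ to $\T^d\times\R^d$ \emph{close to the identity} if $\Phi=\id+\phi$, where $\phi$ is $\R^{2d}$-valued, with supremum and Lipschitz constant at most $1/10$. A smooth map of this kind is an embedding.

\begin{theorem}\label{t:alt}
There are integers $r$ and $A$, depending only on $d$, with the following property. Let $M\ge2$, let $H\in C^\infty(\T^d\times B_3)$ be real, and let $N(\xi)$ be its mean in $x$. Suppose that
\begin{equation}\label{eq:hyp}
\|H\|_r\le M,\qquad \nabla^2N\ge M^{-1},\qquad \|H-N\|_0\le M^{-A}.
\end{equation}
Then at least one of the following holds.
\begin{enumerate}
\item[(a)] There is a $C^\infty$ symplectic map $\Phi:\T^d\times B_2\to\T^d\times B_3$, close to the identity, such that $H\circ\Phi$ depends only on $\xi$.
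\item[(b)] There are a Kronecker torus $\K$ of $H$ and a point $(x_*,\xi_*)\in\T^d\times B_3$ such that
\begin{equation}\label{eq:cone}
\dist(x,x_*)>|\xi-\xi_*|\qquad\text{for all }(x,\xi)\in\K .
\end{equation}
In particular $\pi(\K)\ne\T^d$.
\end{enumerate}
\end{theorem}

Poincar\'e \cite[Chapter V]{Poi} observed that integrability is obstructed by the Fourier coefficients of the perturbation on the corresponding resonances. We run a Newton scheme. If at some step one of these coefficients is not negligible, it creates a torus as in (b). Otherwise the cohomological equation can be solved without small divisors at every step, and the scheme converges.

Related ideas appear elsewhere. Smallness of resonant coefficients is the starting point of Avila, De Simoi and Kaloshin \cite{ADK} for the local Birkhoff conjecture, and Ito \cite{Ito} uses a Newton scheme in which integrability removes the small divisors. Here integrability is not assumed. The key point is that \emph{any} nonconstant resonant potential yields a secondary torus, with polynomial bounds (Proposition~\ref{p:res} and Lemma~\ref{l:twist}).

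The passage to waves uses a construction going back to Lazutkin and Colin de Verdi\`ere \cite{Laz,CdV}. We include a proof of the version we need.

\begin{proposition}\label{p:quasi}
If $\K$ is a Kronecker torus of $H_g$, every nonempty open set $U$ with $\overline U\cap\pi(\K)=\emptyset$ is invisible.
\end{proposition}

\subsection{Some open questions}

\begin{enumerate}
\item Theorem~\ref{t:rigid} is local in the metric. We do not know whether (iv) characterizes flatness among all metrics on $\T^d$. Our method says nothing about a metric without a Kronecker torus.
\item We have not tried to make $r$ small. Does the theorem hold with $r=2$, that is, under a smallness assumption on the curvature alone?
\end{enumerate}

\part{From invariant tori to slow decay}

\section{Proof of Theorems~\ref{t:rigid} and \ref{t:graph} assuming Theorem~\ref{t:alt} and Proposition~\ref{p:quasi}}

\begin{lemma}\label{l:slow}
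If $U$ is invisible and $b$ vanishes outside $U$, then \eqref{eq:wave} is not stable at any rate $t^{-\alpha}$, $\alpha>0$.
\end{lemma}

\begin{proof}
The function $v_j=e^{is_jt}u_j$ solves \eqref{eq:wave} up to a source of $L^2$ norm $O(s_j^{-\infty})$, uniformly in $t$. Let $w_j$ be the exact solution with the same initial data. These data have norm $O(s_j^2)$ in $H^2\times H^1$. The energy inequality gives $E(w_j-v_j,t)^{1/2}\le t\,O(s_j^{-\infty})$, while $E(v_j,t)^{1/2}\ge s_j/\sqrt2$. At time $t=s_j^n$, stability would therefore give $s_j/2\le Cs_j^{2-n\alpha}$ for large $j$. This is false when $n\alpha>1$.
\end{proof}

For every metric, (ii)$\Rightarrow$(iii) is \cite[Theorem~2.3]{AL}, (iii)$\Rightarrow$(iv) is obvious, and (iv)$\Rightarrow$(v) follows from the lemma. By Proposition~\ref{p:quasi}, assertion (v) implies that
\begin{equation}\label{eq:onto}
\text{every Kronecker torus of $H_g$ projects onto $\T^d$.}
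\end{equation}
Note also that in case (a) of Theorem~\ref{t:alt} the image of $\Phi$ contains $\T^d\times B_1$, by the contraction principle.

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
The implication (i)$\Rightarrow$(ii) was recalled in Section~1. It remains to deduce (i) from \eqref{eq:onto}.

After a diffeomorphism, the given flat metric $g_0$ has constant coefficients. Fix $M\ge2$ with $\|H_{g_0}\|_r\le M/2$ on $\T^d\times B_3$ and $\nabla^2H_{g_0}\ge2/M$. Then $H_g$ satisfies \eqref{eq:hyp} for $g$ in a $C^r$ neighbourhood of $g_0$. Case (b) is excluded by \eqref{eq:onto}, so (a) holds.

The tori $\Phi(\T^d\times\{\xi\})$ are smooth invariant Lagrangian graphs, $H_g$ is constant on each of them, and they cover $\T^d\times B_1$. Hence every geodesic, run at a small enough speed, lies on such a graph. On the universal cover this graph is that of $dS$, where $|dS|_g$ is a positive constant. The geodesic is a gradient line of $S$, so it minimizes the distance between any two of its points. Therefore $g$ has no conjugate points. A Riemannian torus without conjugate points is flat, by the theorem of Hopf \cite{Hop} for $d=2$ and of Burago and Ivanov \cite{BI} in general.
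\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:graph}]
The torus $\K$ is the graph of a closed one-form. Translate the fibres by this form, then apply the cotangent lift of the diffeomorphism that linearizes the flow on $\K$. Both maps are symplectic and send fibres to fibres. They bring $\K$ to the zero section and $H_g$ to
$$H=\mathrm{const}+\omega\cdot\xi+\langle Q(x)\xi,\xi\rangle,\qquad Q(x)>0.$$

We now use the Birkhoff normal form. For $j=2,\dots,3A$ in turn, let $H^{(j)}$ be the term of degree $j$ in $\xi$ of the current Hamiltonian, and $\overline{H^{(j)}}$ its mean in $x$. As $\omega$ is Diophantine, the equation $\omega\cdot\d_x\psi_j=H^{(j)}-\overline{H^{(j)}}$ has a smooth solution, homogeneous of degree $j$ in $\xi$. Composing with the time-one map of $\psi_j$ replaces $H^{(j)}$ by its mean and leaves the lower terms unchanged. The composition $\Psi$ of these maps satisfies
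$$H\circ\Psi=P(\xi)+O(|\xi|^{3A+1}),$$
where $P$ is a polynomial with $\nabla^2P(0)=2\overline Q>0$.

For small $\rho$, the function $H_\rho(x,\xi)=H\circ\Psi(x,\rho\xi)$ satisfies \eqref{eq:hyp} with $M=\rho^{-3}$. The dilation multiplies the symplectic form by a constant, so it only rescales time.

Suppose that (b) holds for $H_\rho$. In the dilated variables, $\Psi$ is the composition of the time-one maps of $\rho^{j-1}\psi_j$, so it is close to the identity for small $\rho$. By \eqref{eq:cone}, each point $(x,\xi)$ of the torus given by (b) satisfies
$$\dist\big(\pi\Psi(x,\xi),\pi\Psi(x_*,\xi_*)\big)\ge\tfrac45\dist(x,x_*)>0.$$
This contradicts \eqref{eq:onto}. Hence (a) holds, and undoing the dilation gives action--angle coordinates near $\K$.
\end{proof}

\section{Proof of Proposition~\ref{p:quasi}}

The function $H_g$ is a positive constant on $\K$, and by homogeneity we may take it to be $1$. Identify $\K$ with $\T^d_\theta$, so that the Hamiltonian vector field is $\omega\cdot\d_\theta$, and put $D=-i\d_\theta$. An \emph{amplitude} is a family of functions on $\K$, indexed by $h\in(0,1]$ and bounded in $C^\infty$.

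We use the standard calculus of oscillatory integrals \cite{Dui,MF}. Cover $\K$ by finitely many small balls $O_j$, each parametrized by a nondegenerate phase function. To an amplitude $a$ supported in a compact subset of $O_j$ corresponds an oscillatory integral $T_ja$ with principal symbol $a|d\theta|^{1/2}$. It is bounded in $L^2$, and it is $O(h^\infty)$ away from $\pi(\K)$. Modulo $O(h^\infty)$,
\begin{align}
(-h^2\Delta-1)T_ja&=T_j(h\,\omega\cdot Da+h^2a'),\label{eq:transp}\\
T_ja&=c_{ij}\,T_i(a+ha'')\qquad\text{if }\supp a\subset O_i\cap O_j.\label{eq:trans}
\end{align}
Here $a',a''$ are amplitudes supported in $\supp a$. The $c_{ij}(h)$ are constants of modulus one (the action and Maslov factors), and they form a cocycle. In \eqref{eq:transp} we used that $d\theta$ is invariant and that $\Delta$ has no subprincipal symbol.

The cocycle defines a flat unitary line bundle on $\T^d$, and such a bundle is determined by its holonomy. Hence there are $\vartheta(h)\in[0,1)^d$ and functions $e_j$ on $O_j$, each a unimodular constant times a branch of $e^{i\vartheta\cdot\theta}$, such that $e_i=c_{ij}e_j$. Their derivatives are bounded uniformly in $h$. With a partition of unity $(\zeta_j)$, set
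$$Ta=\sum_jT_j(e_j\zeta_ja).$$
Since $\K$ is embedded, $\|Ta\|^2_{L^2}=c\|a\|_{L^2}^2+O(h)$ with $c>0$. Iterating \eqref{eq:trans} shows that each $T_j(e_ja)$ equals $T(a+h\tilde a)$ modulo $O(h^\infty)$, for some amplitude $\tilde a$. Thus, for every amplitude $a$ there is an amplitude $a^\sharp$ such that
$$(-h^2\Delta-1-h\,\omega\cdot\vartheta)Ta=T(h\,\omega\cdot Da+h^2a^\sharp)+O(h^\infty).$$

Start from $a=1$ and $z=1+h\,\omega\cdot\vartheta$. Suppose that $(-h^2\Delta-z)Ta=h^{n+1}Tq+O(h^\infty)$ for an amplitude $q$, as is the case for $n=1$. Let $\bar q$ be the mean of $q$. Because $\omega$ is Diophantine, the equation $\omega\cdot Da_n=\bar q-q$ is solved by an amplitude. Replacing $a$ by $a+h^na_n$ and $z$ by $z+h^{n+1}\bar q$ gains one power of $h$.

Borel summation now gives $u_h=T(1+O(h))$ and $z_h=1+O(h)$ with $(-h^2\Delta-z_h)u_h=O(h^\infty)$. As $\Delta$ is selfadjoint and $\|u_h\|_{L^2}$ is bounded below, $\operatorname{Im}z_h=O(h^\infty)$. It remains to normalize $u_h$ and to put $s=h^{-1}(\operatorname{Re}z_h)^{1/2}$. \qed

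\part{Proof of Theorem~\ref{t:alt}: integrability or secondary tori}

We write $f(x,\xi)=\sum_kf_k(\xi)e^{ik\cdot x}$ for Fourier series in $x$. The following proposition says that one resonant coefficient of almost maximal size suffices to create a torus that does not project onto $\T^d$.

\begin{proposition}\label{p:res}
There are integers $\ell\ge5d$ and $A_0\ge2$, depending only on $d$, with the following property. Let $L\ge2$ and $0<\eps\le L^{-A_0}$. Let $H=N(\xi)+f(x,\xi)$, with $N$ and $f$ smooth and real on $\T^d\times B(\xi_0,1/L)$, and
$$\|N\|_\ell\le L,\qquad\nabla^2N\ge1/L,\qquad\|f\|_\ell\le L\eps.$$
Suppose that some $k\in\Z^d$ satisfies
$$0<|k|\le L,\qquad k\cdot\nabla N(\xi_0)=0,\qquad|f_k(\xi_0)|\ge\eps/L.$$
Then this domain contains a Kronecker torus $\K$ of $H$ and a point $(x_*,\xi_*)$ such that $\dist(x,x_*)>2|\xi-\xi_*|$ on $\K$.
\end{proposition}

\section{Proof of Theorem~\ref{t:alt} assuming Proposition~\ref{p:res}}

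The estimates on $C^s$ norms used in this section are recalled in Appendix~\ref{app}.

\subsection{The cohomological equation}

\begin{lemma}\label{l:cohom}
Let $2\le\rho\le3$, $0<\delta\le1/8$ and $M\ge2$. Suppose that $\|N\|_3\le2M$ and $\nabla^2N\ge1/(2M)$ on $B_\rho$, and let $f\in C^\infty(\T^d\times B_\rho)$ be real, with mean zero in $x$. There are smooth real functions $\chi,R$ on $\T^d\times B_{\rho-2\delta}$ such that $\nabla N\cdot\d_x\chi=f-R$ and
\begin{align}
\|R\|_0&\le\sum_{k\ne0}\sup\big\{|f_k(\xi)|:\ \xi\in B_{\rho-\delta},\ k\cdot\nabla N(\xi)=0\big\},\label{eq:R}\\
\|\chi\|_s&\le(M/\delta)^{C(d,s)}\big(\|f\|_{s+d+2}+\|f\|_{d+3}\|N\|_{s+2}\big),\qquad s\ge0.\label{eq:chi}
\end{align}
A supremum over the empty set is taken to be zero.
\end{lemma}

\begin{proof}
Fix $k\neq0$, and put $v=k/|k|$ and $\varphi=v\cdot\nabla N$. Then $\d_v\varphi\ge1/(2M)$. If $\xi\in B_{\rho-2\delta}$ and $|\varphi(\xi)|<\delta/(2M)$, there is a unique $t(\xi)\in(-\delta,\delta)$ with $\varphi(\xi-t(\xi)v)=0$, and it is smooth in $\xi$.

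Choose an even $\beta_0\in C_c^\infty((-\frac12,\frac12);[0,1])$ equal to $1$ near $0$, and let $\beta=\beta_0(M\varphi/\delta)$. Define
$$R_k(\xi)=\beta(\xi)f_k(\xi-t(\xi)v),\qquad
i|k|\chi_k=\frac{(1-\beta)f_k}{\varphi}+\beta\,\frac{\int_0^1\d_vf_k(\xi-ut(\xi)v)\,du}{\int_0^1\d_v\varphi(\xi-ut(\xi)v)\,du}.$$
By the fundamental theorem of calculus, $i(k\cdot\nabla N)\chi_k=f_k-R_k$. The two denominators are bounded below in modulus by $c\delta/M$ on the supports of their cutoffs. The estimates for products, quotients, compositions and implicit functions give, uniformly in $k$,
$$\|\chi_k\|_0\le(M/\delta)^C\|f_k\|_1,\qquad
\|\chi_k\|_s\le(M/\delta)^{C}\big(\|f_k\|_{s+1}+\|f_k\|_2\|N\|_{s+2}\big).$$
We also have $\|f_k\|_j\le C|k|^{-m}\|f\|_{j+m}$ and $\|\chi_ke^{ik\cdot x}\|_s\le C(|k|^s\|\chi_k\|_0+\|\chi_k\|_s)$. Summing over $k$ proves \eqref{eq:chi} for $\chi=\sum\chi_ke^{ik\cdot x}$, and \eqref{eq:R} is immediate for $R=\sum R_ke^{ik\cdot x}$. Changing $k$ to $-k$ conjugates $\chi_k$ and $R_k$, so both sums are real.
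\end{proof}

\subsection{The iteration}

With $\ell$ and $A_0$ from Proposition~\ref{p:res}, fix
$$\sigma=1/A_0,\qquad\mu=d+2,\qquad\eta=\frac{\sigma}{2\mu+4},\qquad r\ge4\ell/\eta.$$
The integer $A$ is chosen last. Set
$$\eps_0=M^{-A},\qquad\eps_{n+1}=\eps_n^{1+\sigma/2},\qquad\rho_n=2+2^{-n},\qquad D_n=\T^d\times B_{\rho_n}.$$
At step $n$, we write $X\lesssim Y$ if $X\le(2^nM)^CY$, where $C$ depends only on $d$ and on the orders of the norms involved. For a given $C$, the inequality
\begin{equation}\label{eq:absorb}
(2^nM)^C\le\eps_n^{-\eta/2}
\end{equation}
holds for all $n$ if $A$ is large. Once $A$ is fixed, it holds for any $C$ if $n$ is large.

Starting from $H_0=H$, we construct smooth Hamiltonians $H_n=N_n(\xi)+f_n$ on $D_n$, with $f_n$ of mean zero, such that
\begin{equation}\label{eq:ind}
\|f_n\|_0\le\eps_n,\qquad\|H_n\|_r\le\eps_n^{-1},\qquad\|N_n-N\|_\ell\le\sum_{j<n}\eps_j^{1/2}.
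\end{equation}
Assume \eqref{eq:ind}, and write $\eps=\eps_n$ and $\delta=2^{-n}/8$. For large $A$ we have $\|N_n\|_\ell\le2M$ and $\nabla^2N_n\ge1/(2M)$. Interpolation gives $\|f_n\|_\ell\lesssim\eps^{1-2\ell/r}$, so that
\begin{equation}\label{eq:low}
\|f_n\|_\ell\le\eps^{1-\eta}.
\end{equation}

We continue the construction only if
\begin{equation}\label{eq:small}
|(f_n)_k(\xi)|\le\eps^{1+\sigma}\quad\text{whenever }0<|k|\le\eps^{-\sigma},\ \ \xi\in B_{\rho_n-\delta},\ \ k\cdot\nabla N_n(\xi)=0.
\end{equation}
In that case, apply Lemma~\ref{l:cohom} to $N_n$ and $f_n$. In \eqref{eq:R}, use \eqref{eq:small} for $|k|\le\eps^{-\sigma/(4d)}$, and $|(f_n)_k|\lesssim\eps^{1-\eta}|k|^{-\ell}$ for the other $k$. Since $\ell\ge5d$, we get
$$\|R\|_0\lesssim\eps^{1+3\sigma/4}+\eps^{1-\eta+\sigma}\lesssim\eps^{1+3\sigma/4}.$$
By \eqref{eq:chi} and \eqref{eq:low}, $\|\chi\|_3\lesssim\eps^{1-\eta}$ and $\|\chi\|_{s-\mu}\lesssim\|H_n\|_s$ for $s\ge r$. Let $\psi=S_\Lambda\chi$ be the smoothing of $\chi$ at frequency $\Lambda=\eps^{-\eta}$. Then, for $s\ge r$,
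\begin{equation}\label{eq:psi}
\|\psi\|_3\lesssim\eps^{1-\eta},\qquad\|\psi\|_{s+1}\lesssim\Lambda^{\mu+1}\|H_n\|_s,\qquad
\|\psi-\chi\|_1\lesssim\Lambda^{\mu+1-r}\eps^{-1}\le\eps^2.
\end{equation}

Let $\Phi_n$ be the time-one map of $\dot x=\d_\xi\psi$, $\dot\xi=-\d_x\psi$. We have $\|\Phi_n-\id\|_1\lesssim\eps^{1-\eta}$, so $\Phi_n$ maps $D_{n+1}$ into $\T^d\times B_{\rho_n-2\delta}$. Put $H_{n+1}=H_n\circ\Phi_n$. Taylor's formula along the flow gives
$$H_{n+1}=N_n+R+\nabla N_n\cdot\d_x(\chi-\psi)+R',\qquad
\|R'\|_0\lesssim\|\psi\|_2^2+\|f_n\|_1\|\psi\|_1\lesssim\eps^{2-2\eta}.$$
Hence $\|H_{n+1}-N_n\|_0\lesssim\eps^{1+3\sigma/4}$. By \eqref{eq:absorb}, both $\|f_{n+1}\|_0$ and $\|N_{n+1}-N_n\|_0$ are at most $\eps_{n+1}$.

For the high norms, \eqref{eq:psi} yields
$$\|H_{n+1}\|_s\lesssim\|H_n\|_s+\|H_n\|_1\|\psi\|_{s+1}\lesssim\Lambda^{\mu+1}\|H_n\|_s.$$
As $\eta(\mu+2)=\sigma/2$, it follows that
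\begin{equation}\label{eq:high}
\eps_{n+1}\|H_{n+1}\|_s\le\eps_n\|H_n\|_s .
\end{equation}
This holds for all $n$ when $s=r$, and for $n$ large enough when $s>r$. Finally, interpolating between the $C^0$ and $C^r$ bounds gives $\|N_{n+1}-N_n\|_\ell\le\eps_n^{1/2}$. This proves \eqref{eq:ind} at step $n+1$.

\subsection{End of the proof}

For large $A$, each map $\Psi_n=\Phi_0\circ\dots\circ\Phi_{n-1}:D_n\to D_0$ is close to the identity, and $H\circ\Psi_n=H_n$.

Suppose first that \eqref{eq:small} fails at some step $n$. Take $L=\eps_n^{-\sigma}$. Then $\eps_n=L^{-A_0}$, and $L\ge\max(2M,1/\delta)$ by \eqref{eq:absorb}. In view of \eqref{eq:low}, Proposition~\ref{p:res} applies to $H_n$ and gives a torus $\K$ and a point $(x_*,\xi_*)$. Let $(x,\xi)\in\K$ and $\varrho=\dist(x,x_*)$. The two points are at distance at most $3\varrho/2$. Their images under $\Psi_n$ are therefore at least $0.85\varrho$ apart in $x$, and at most $0.65\varrho$ apart in $\xi$. Thus $\Psi_n(\K)$ satisfies (b).

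Suppose now that \eqref{eq:small} holds at every step. By \eqref{eq:high}, $\|H_n\|_s\le C_s\eps_n^{-1}$ for every $s$, with $C_s$ independent of $n$. By \eqref{eq:psi}, $\|\Phi_n-\id\|_s\le C_s'\eps_n^{-2}$ for every $s$. Interpolating with $\|\Phi_n-\id\|_0\le\eps_n^{1-2\eta}$ gives
$$\|\Phi_n-\id\|_s\le C_s''\eps_n^{1/2}\qquad\text{for every }s.$$
These bounds are summable, so $\Psi_n$ converges in $C^\infty(\T^d\times B_2)$ to a symplectic map $\Phi$ close to the identity. Since $f_n\to0$, the function $H\circ\Phi$ does not depend on $x$. This is (a). \qed

\section{Proof of Proposition~\ref{p:res}: a torus inside a resonance}

Let $\ell_0$ be the integer of Theorem~\ref{t:kam}, and set $\ell=\ell_0+5d$. In this section and the next, a quantity is \emph{controlled} if it is at most $L^C$, where $C$ depends only on $d$. A positive quantity is \emph{controlled from below} if its inverse is controlled. The exponent $A_0$ is chosen at the end, larger than a fixed multiple of all the exponents $C$ that occur.

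We use two lemmata. The first one finds an orbit with nonzero twist in an arbitrary potential. Its proof is given in Section~\ref{s:twist}.

\begin{lemma}\label{l:twist}
Let $F(t,p)=\frac12ap^2+V(t)$, where $a>0$ and $V$ is smooth, $2\pi$-periodic and maximal at $0$. Suppose that $a^{\pm1}$, $\|V\|_{\ell-2}$ and $(\osc V)^{-1}$ are controlled. Then there are $\delta>0$, controlled from below, and a smooth symplectic embedding
$$\T\times(-\delta,\delta)\ni(\theta_1,I_1)\longmapsto(t,p)\in[\delta,2\pi-\delta]\times\R$$
with controlled $C^{\ell_0}$ norm, such that $F=\mathcal E(I_1)$, the norm $\|\mathcal E\|_{\ell_0+2}$ is controlled, and $|\mathcal E''(0)|\ge\delta$.
\end{lemma}

The second one is the KAM theorem with polynomial constants. It is essential that the size of $\lambda$ plays no role.

\begin{lemma}\label{l:kam}
Let $G=\lambda\cdot I+G_0(I)+R(\theta,I)$ be smooth on $\T^d\times B_\delta$, with $\lambda\in\R^d$ arbitrary. Suppose that $\delta^{-1}$, $\|G_0\|_{\ell_0+2}$ and $|\nabla^2G_0(0)^{-1}|$ are controlled. There is $\kappa>0$, controlled from below, such that $G$ has a Kronecker torus whenever $\|R\|_{\ell_0}\le\kappa$.
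\end{lemma}

\begin{proof}
The map $I\mapsto\lambda+\nabla G_0(I)$ has an inverse $\nu\mapsto I(\nu)\in B_{\delta/2}$ on a ball whose radius $\delta'<1$ is controlled from below. Its derivatives up to order $\ell_0$ are controlled.

In the concentric ball of radius $\delta'/2$, the vectors $\omega$ such that $|m\cdot\omega|<\gamma|m|^{-d}$ for some $m\ne0$ have relative measure at most $C(\gamma/\delta')\sum_m|m|^{-d-1}$. For $\gamma=c\delta'$, with $c=c(d)<1/4$ small, we can therefore choose $\omega$ in that ball outside this set.

For $\nu\in B(\omega,2\gamma)$ and $\rho\le\delta/2$, substitute $I=I(\nu)+\rho J$, with $J\in B_1$, and divide $G$ by $\rho$. Up to a function of $\nu$, the result is $\nu\cdot J+P$, where
$$P=\rho\int_0^1(1-u)\big\langle\nabla^2G_0(I(\nu)+u\rho J)J,J\big\rangle\,du+\rho^{-1}R(\theta,I(\nu)+\rho J).$$
Thus $\|P\|_{\ell_0}\le L^C(\rho+\kappa/\rho)$. With $\rho=\sqrt\kappa$ and $\kappa$ a suitable negative power of $L$, Theorem~\ref{t:kam} applies.
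\end{proof}

\paragraph{Step 1: moving to a simple resonance.}
Let $k_0$ be the primitive integer vector in the direction of $k$. On the ball $B(\xi_0,\delta_1)$, where $\delta_1=c(d)L^{-2}\le1/(2L)$, we have $|f_k|\ge\eps/(2L)$. By convexity, the image of this ball under $\nabla N$ contains the ball of radius $\delta_1/L$ about $\nabla N(\xi_0)\in k_0^\perp$. Let $\Omega$ be the intersection of the latter ball with $k_0^\perp$.

If $m\in\Z^d\setminus\Z k_0$, then $|m\wedge k_0|\ge1$, so the projection of $m$ on $k_0^\perp$ has length at least $1/L$. The set $\{|m\cdot\omega|<\gamma_1|m|^{-d-1}\}$ thus has relative measure at most $C\gamma_1L^2\delta_1^{-1}|m|^{-d-1}$ in $\Omega$. Summing over $m$, we find $\gamma_1$, controlled from below, and $\xi_*\in B(\xi_0,\delta_1)$, such that $\omega_*=\nabla N(\xi_*)$ satisfies
$$k_0\cdot\omega_*=0,\qquad|m\cdot\omega_*|\ge\gamma_1|m|^{-d-1}\quad\text{for }m\notin\Z k_0.$$

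\paragraph{Step 2: averaging.}
Define the smooth real functions
$$V(t)=\frac1\eps\sum_{j\in\Z}f_{jk_0}(\xi_*)e^{ijt},\qquad
S(x)=-\sum_{m\notin\Z k_0}\frac{f_m(\xi_*)}{i\,m\cdot\omega_*}e^{im\cdot x}.$$
They satisfy $\omega_*\cdot\nabla S+f(x,\xi_*)=\eps V(k_0\cdot x)$. Since $|f_m|\le CL\eps|m|^{-\ell}$ and $\ell\ge\ell_0+2d+3$, the norms $\|V\|_{\ell-2}$ and $\eps^{-1}\|S\|_{\ell_0+1}$ are controlled. Moreover,
$$\osc V\ge\eps^{-1}|f_k(\xi_*)|\ge1/(2L).$$
After a translation in $x$, we may assume that $V$ is maximal at $0$. We set $x_*=0$.

Substitute
\begin{equation}\label{eq:sub}
\xi=\xi_*+\nabla S(x)+\sqrt\eps\,y,\qquad G=\eps^{-1}\big(H-N(\xi_*)\big).
\end{equation}
This multiplies the symplectic form and the Hamiltonian by constants, so it preserves Kronecker tori. With $Q=\nabla^2N(\xi_*)$, Taylor's formula gives
$$G=\eps^{-1/2}\omega_*\cdot y+\tfrac12\langle Qy,y\rangle+V(k_0\cdot x)+R(x,y),\qquad\|R\|_{\ell_0}\le L^C\sqrt\eps,$$
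on any region where $|y|$ has a fixed controlled bound. For large $A_0$, such a region lies in the domain of $H$.

\paragraph{Step 3: separation of variables.}
Applying B\'ezout's identity $d-1$ times, we complete $k_0$ to a matrix $W\in GL(d,\Z)$ with first row $k_0$ and with $W^{\pm1}$ controlled. Put $(t,x')=Wx$ and $y=W^{\mathsf T}(y_1,y')$. Since $k_0\cdot\omega_*=0$, we have $\omega_*\cdot y=\omega'\cdot y'$ for some $\omega'\in\R^{d-1}$. Completing the square,
$$\langle Qy,y\rangle=a(y_1+\beta\cdot y')^2+\langle Q'y',y'\rangle,$$
where $a>0$, $Q'>0$, and $a^{\pm1}$, $\beta$, $(Q')^{\pm1}$ are controlled.

On the slab $0<t<2\pi$, set $p=y_1+\beta\cdot y'$ and $\theta'=x'-t\beta\in\T^{d-1}$. This change is symplectic, because $y_1\,dt+y'\cdot dx'=p\,dt+y'\cdot d\theta'$. It gives
$$G=\eps^{-1/2}\omega'\cdot y'+\tfrac12\langle Q'y',y'\rangle+\tfrac12ap^2+V(t)+R.$$

\paragraph{Step 4: conclusion.}
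Apply Lemma~\ref{l:twist}, and let $\theta=(\theta_1,\theta')$ and $I=(I_1,y')\in B_{\delta/2}$. The variable $y$ is controlled on this domain. The Hamiltonian has the form required in Lemma~\ref{l:kam}, with
$$\lambda=(0,\eps^{-1/2}\omega'),\qquad G_0(I)=\mathcal E(I_1)+\tfrac12\langle Q'y',y'\rangle,\qquad\|R\|_{\ell_0}\le L^C\sqrt\eps .$$
The Hessian of $G_0$ at $0$ is block diagonal, and its inverse is controlled. For large $A_0$ we obtain a Kronecker torus $\K$.

On $\K$ we have $k_0\cdot x=t\in[\delta,2\pi-\delta]$, so that $\dist(x,x_*)\ge\delta/L$. On the other hand, \eqref{eq:sub} gives $|\xi-\xi_*|\le L^C\sqrt\eps$. Increasing $A_0$ once more proves the proposition. \qed

\section{Proof of Lemma~\ref{l:twist}: every potential has a twisting orbit}\label{s:twist}

We cannot work near a critical point of $V$, since all of them may be degenerate. Instead we raise the energy of a regular orbit until one of its turning points is almost critical. An Abel transform then shows that the period must have increased at a definite rate somewhere on the way.

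\paragraph{Step 1: a family of closed orbits.}
Let $K\ge1$ be a controlled bound for $\|V\|_2$, and let $\kappa_0=\osc V/(4\pi)$. The set $V(\{|V'|\le\kappa_0\})$ has measure at most $2\pi\kappa_0<\osc V$. Hence there is $E_0\in(\min V,\max V)$ such that $|V'|>\kappa_0$ on $\{V=E_0\}$. Let $J$ be a component of $\{V<E_0\}$ in $(0,2\pi)$.

Continue the endpoints of $J$ to solutions $t_-(E)<t_+(E)$ of $V(t)=E$, for $E\ge E_0$. As long as the slopes do not vanish,
$$t_\pm'=1/V'(t_\pm),\qquad\frac{d}{dE}V'(t_\pm)^2=2V''(t_\pm).$$
With $q=\kappa_0^2/(8K)$, it follows that $|V'(t_\pm)|\ge\kappa_0/2$ for $E\le E_0+2q$.

Fix $\kappa\in(0,\kappa_0/2)$, to be chosen below. Let $E_*>E_0+2q$ be the first energy at which one of $|V'(t_\pm)|$ equals $\kappa$. It exists because $V$ is bounded. Since $V'(0)=V'(2\pi)=0$,
\begin{equation}\label{eq:margin}
\kappa/K\le t_-(E)<t_+(E)\le2\pi-\kappa/K,\qquad E_0\le E\le E_* .
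\end{equation}
For these energies, $V<E$ on $(t_-,t_+)$, and the part $\Gamma_E$ of $\{F=E\}$ over $[t_-,t_+]$ is a regular closed orbit. Its period $T(E)$ is smooth in $E$. With $c=\sqrt{2/a}$ and $w=t_+-t_-$,
$$\frac{T(E)}c=\int_{t_-(E)}^{t_+(E)}\frac{dt}{\sqrt{E-V(t)}}=\int_J\frac{dt}{\sqrt{E-V(t)}}+\int_{E_0}^E\frac{w'(z)\,dz}{\sqrt{E-z}} .$$
At $E_1=E_0+q$ this gives $T(E_1)\le c\,(2\pi q^{-1/2}+8q^{1/2}/\kappa_0)$. This bound is controlled and does not involve $\kappa$.

\paragraph{Step 2: the period is not constant.}
For $E_1<E\le E_*$, let
$$\mathcal A(E)=\int_{E_1}^E\frac{T(z)\,dz}{\sqrt{E-z}} .$$
By Fubini's theorem,
$$\frac{\mathcal A(E)}c=\pi\big(w(E)-w(E_1)\big)+2\int_{t_-(E_1)}^{t_+(E_1)}\arcsin\sqrt{\frac{E-E_1}{E-V(t)}}\;dt .$$
In the last integral $V(t)\le E_1$, so the integrand is nondecreasing in $E$. Therefore
$$\mathcal A'(E_*)\ge c\pi w'(E_*)\ge c\pi/\kappa .$$
On the other hand, differentiating $\mathcal A(E)=\int_0^{E-E_1}T(E-u)u^{-1/2}du$ gives
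$$\mathcal A'(E_*)=\frac{T(E_1)}{\sqrt{E_*-E_1}}+\int_{E_1}^{E_*}\frac{T'(z)\,dz}{\sqrt{E_*-z}} .$$
If $T'\le1$ on $[E_1,E_*]$, we obtain
$$c\pi/\kappa\le T(E_1)q^{-1/2}+2\sqrt{\osc V}.$$
The right-hand side is controlled and independent of $\kappa$. We choose $\kappa$, controlled from below, so that this inequality fails. Then $T'(\bar E)>1$ for some $\bar E\in[E_1,E_*]$.

\paragraph{Step 3: action--angle coordinates.}
On $\Gamma_{\bar E}$, the gradient of $F$ is controlled from below. Indeed, $|p|\ge\sqrt{2q/a}$ over $J$, and $|V'|\ge\kappa$ over the rest of $[t_-,t_+]$. The length of $\Gamma_{\bar E}$ is controlled, because $|p|$ has controlled slope over $J$ and is monotone on each of the two remaining intervals. This length is at least $w(\bar E)\ge2\kappa/K$. Hence $T(\bar E)^{\pm1}$ is controlled.

We can thus cover $\Gamma_{\bar E}$ by a controlled number of flow boxes, whose size is controlled from below. In each box, $F$ and the time elapsed from a transversal segment are coordinates. By the implicit function theorem, these coordinates and their inverses have controlled derivatives up to order $\ell_0+3\le\ell-4$. The same is true of the transit times between consecutive transversals, as functions of $E$. The period, and the time $\tau$ elapsed from the first transversal, are sums of a controlled number of such functions. They therefore have controlled derivatives up to that order, on an interval about $\bar E$ whose length is controlled from below.

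Put
$$I_1=\frac1{2\pi}\int_{\bar E}^FT(z)\,dz,\qquad\theta_1=\frac{2\pi\tau}{T(F)} .$$
Then $d\theta_1\wedge dI_1=d\tau\wedge dF=dt\wedge dp$, and $F=\mathcal E(I_1)$ with
$$\mathcal E'=2\pi/T,\qquad\mathcal E''=-4\pi^2T'/T^3.$$
By Step 2, $|\mathcal E''(0)|$ is controlled from below. By \eqref{eq:margin}, the annulus $|I_1|<\delta$ lies over $[\delta,2\pi-\delta]$ for a suitable $\delta$ controlled from below. \qed

\appendix
\section{The KAM theorem and estimates in $C^s$}\label{app}

We use the KAM theorem with the frequency as a parameter, in the form introduced by P\"oschel \cite{Pos}. The following $C^\infty$ statement is contained in \cite[Theorem~10.1]{PT}, with Diophantine exponent $\tau=d$. See also \cite[Theorem~B]{Bou} for finite differentiability.

\begin{theorem}\label{t:kam}
There are an integer $\ell_0$ and a constant $c_0>0$, depending only on $d$, with the following property. Let $0<\gamma<1$, and let $\omega\in\R^d$ satisfy $|m\cdot\omega|\ge\gamma|m|^{-d}$ for all $m\in\Z^d\setminus\{0\}$. Let $P(\theta,J,\nu)$ be smooth and real on $\T^d\times B_1\times B(\omega,2\gamma)$, with $\|P\|_{\ell_0}\le c_0\gamma$. Then for some $\nu\in B(\omega,2\gamma)$, the Hamiltonian $\nu\cdot J+P(\theta,J,\nu)$ has a Kronecker torus of frequency $\omega$ in $\T^d\times B_1$.
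\end{theorem}

We also use the following standard estimates, on a ball or on its product with $\T^d$ (see \cite[Appendix~A]{Hor} and \cite{Ham}):
\begin{gather*}
\|u\|_j\le C\|u\|_0^{1-j/s}\|u\|_s^{j/s}\quad(j\le s),\qquad
\|uv\|_s\le C(\|u\|_s\|v\|_0+\|u\|_0\|v\|_s),\\
\|u\circ(\id+\phi)\|_s\le C(1+\|\phi\|_1)^s(\|u\|_s+\|u\|_1\|\phi\|_s).
\end{gather*}
They imply bounds of the same kind for quotients and implicit functions. These bounds are linear in the $C^s$ norms. Their constants are polynomial in the $C^1$ norms, in the inverse of the relevant lower bound, and in the inverse of the radius of the ball. The time-one map $\Phi$ of a vector field $Y$ with $\|Y\|_1\le1$ satisfies $\|\Phi-\id\|_s\le C\|Y\|_s$.

Finally, on $\T^d\times B_\rho$ with $1\le\rho\le3$, extension followed by convolution gives smoothing operators $S_\Lambda$, $\Lambda\ge1$, which preserve real functions and satisfy
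$$\|S_\Lambda u\|_{s+j}\le C\Lambda^j\|u\|_s,\qquad\|u-S_\Lambda u\|_s\le C\Lambda^{-j}\|u\|_{s+j},\qquad s,j\ge0.$$

\end{document}
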